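\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Ad}{\operatorname{Ad}}

\begin{document}

\title[The curvature operator of ancient Ricci flows]{The curvature operator of ancient Ricci flows in dimensions at most seven}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The Hamilton--Ivey estimate, in the local form due to B.-L.~Chen \cite{Chen}, implies that every complete ancient solution to the Ricci flow in dimension three has nonnegative curvature operator. This is the curvature condition in Perelman's theory of $\kappa$-solutions \cite{Perelman}. In higher dimensions, the known estimates stop at a weaker condition.

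Recall that a metric is \textit{weakly PIC2} if $R(z,w,\bar z,\bar w) \geq 0$ for all complex tangent vectors $z,w$. It is \textit{weakly PIC1} if this holds whenever $z \cdot z = z \cdot w = 0$, and it has \textit{nonnegative isotropic curvature} if this holds whenever, in addition, $w \cdot w = 0$. R.~Bamler, E.~Cabezas-Rivas, and B.~Wilking \cite{BCRW} showed that a weakly PIC1 ancient solution with bounded curvature is weakly PIC2. X.~Li and L.~Ni \cite{Li-Ni} removed the curvature bound. It is natural to ask whether such a solution must in fact have nonnegative curvature operator. This is true in dimension four, where H.-D.~Cao and J.~Xie \cite{Cao-Xie} recently proved it assuming only nonnegative isotropic curvature. To our knowledge, the question has been open in every dimension $n \geq 5$. We settle it in dimensions five, six, and seven:

\begin{theorem}
\label{main.theorem}
Let $(M,g(t))$, $t \in (-\infty,T)$, be a complete solution to the Ricci flow of dimension $n \leq 7$. If $g(t)$ is weakly PIC1 for all $t$, then $g(t)$ has nonnegative curvature operator for all $t$.
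\end{theorem}

No curvature bound and no noncollapsing assumption is needed. In particular, Theorem \ref{main.theorem} applies to all complete steady gradient solitons which are weakly PIC1. It also shows that, for $n \leq 7$, weakly PIC2 $\kappa$-solutions are $\kappa$-solutions in the sense of Perelman. For $n \geq 5$, the closest earlier results are classification theorems for noncollapsed solutions with \textit{uniformly} positive isotropic curvature (see \cite{Brendle-Naff}, \cite{Cho-Li}, \cite{Brendle-Tsiamis}). That hypothesis excludes K\"ahler solutions, as well as solutions modeled on $S^2 \times \mathbb{R}^{n-2}$.

Li and Ni \cite{Li-Ni} also proved that an ancient K\"ahler--Ricci flow with nonnegative orthogonal bisectional curvature has nonnegative bisectional curvature. In complex dimension three, we obtain a stronger conclusion:

\begin{theorem}
\label{kahler}
Let $(M,g(t))$, $t \in (-\infty,T)$, be a complete solution to the K\"ahler--Ricci flow of complex dimension $m \leq 3$. If $g(t)$ has nonnegative orthogonal bisectional curvature for all $t$, then $g(t)$ has nonnegative curvature operator for all $t$.
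\end{theorem}

Combining these results with the strong maximum principle of S.~Brendle and R.~Schoen \cite{Brendle-Schoen}, we can treat the borderline case for isotropic curvature:

\begin{theorem}
\label{isotropic}
Let $(M,g(t))$, $t \in (-\infty,T)$, be a complete connected solution to the Ricci flow of dimension $5 \leq n \leq 7$, with bounded curvature on compact time intervals and nonnegative isotropic curvature. Then one of the following holds:
\begin{itemize}
\item[(i)] $g(t)$ has positive isotropic curvature for all $t$.
\item[(ii)] $g(t)$ has nonnegative curvature operator for all $t$.
\end{itemize}
\end{theorem}

Our method does not decide whether Theorem \ref{main.theorem} holds for $n \geq 8$, nor whether (i) implies (ii) in Theorem \ref{isotropic}.

The idea of the proof is as follows. As in the work of Wilking \cite{Wilking}, we regard the curvature operator as a Hermitian form on $\mathfrak{so}(n,\C)$ and study its restriction to adjoint orbits. The hypothesis says that this form is nonnegative on the two smallest nonzero nilpotent orbits. We pass through the remaining nilpotent orbits one at a time. On each of them, we measure the negative part of the curvature against a weight function which vanishes on the smaller orbits.

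The weights cannot be invariant under the complex orthogonal group, and this produces two error terms. We show that the quadratic error term is absorbed by the term $R^2$ in the evolution equation. The linear error term allows growth at a rate of at most $s/4$, where $s$ denotes the scalar curvature. Since $s$ itself grows at a rate of at least $2s/n$, the negative part must vanish if $n \leq 7$. A non-invariant weight was used by Brendle to pass from positive isotropic curvature to PIC1 (\cite{Brendle}, Section 4 and Appendix A). The new ingredients here are the weights on the higher nilpotent orbits and the estimates for the two error terms.

In Section 2, we reduce the problem to an algebraic inequality, by means of a local maximum principle of the kind introduced in \cite{Chen}.

In Section 3, we construct the weights and verify this inequality.

In Section 4, we deduce Theorems \ref{main.theorem}, \ref{kahler}, and \ref{isotropic}.

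\section{A maximum principle for ancient solutions}

We write $a \cdot b$ for the complex bilinear inner product on $\C^n$, and identify $\Lambda^2 \C^n$ with $\mathfrak{so}(n,\C)$ via $(a \wedge b)\,x = (b \cdot x)\,a - (a \cdot x)\,b$. We put $(v,w) = -\frac{1}{2} \tr(vw)$ and $|v|^2 = (v,\bar v)$. Thus $(\xi,a \wedge b) = a \cdot \xi b$. The words orthogonal and orthonormal refer to the Hermitian inner product, while $\perp$ refers to the bilinear one.

We treat two situations at once. In the \textit{Riemannian case}, $K = O(n)$ and $G = O(n,\C)$. In the \textit{K\"ahler case}, $n = 2m$, $K = U(m)$, and $G = GL(m,\C)$. Let $\fk \subset \fg \subset \mathfrak{so}(n,\C)$ be the Lie algebras of $K$ and $G$. By a curvature operator we mean a symmetric endomorphism $R$ of $\Lambda^2 \mathbb{R}^n$ which satisfies the first Bianchi identity and has image in $\fk$. Its scalar curvature is $s = 2 \tr R$, and the associated Hermitian form is $\rho(v,w) = (Rv,\bar w)$. For any Hermitian form $\chi$, we abbreviate $\chi(v,v)$ to $\chi(v)$. Let $I$ be the curvature operator of $S^n$ or of $\mathbb{CP}^m$, respectively. It is positive definite on $\fg$.

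Under the Ricci flow, we have $D_t R = \Delta R + Q(R)$, where $D_t$ is the covariant time derivative and $Q(R) = 2\,(R^2 + R^\#)$. Moreover, $\tr Q(R) = |\Ric|^2$. If $\{b_\alpha\}$ is an orthonormal basis of $\fk$, then
\begin{equation}
\label{Q}
(Q(R)v,\bar v) = 2\,|R\bar v|^2 + \sum_{\alpha,\beta} \rho(b_\alpha,b_\beta)\,\rho([b_\alpha,v],[b_\beta,v])
\end{equation}
for all $v \in \fg$ (see \cite{Hamilton}, \cite{Wilking}).

We say that a continuous function $F$ satisfies $(\partial_t - \Delta)F \leq f$ at a point if there is a smooth function $\varphi \leq F$, defined nearby, such that $\varphi = F$ and $(\partial_t - \Delta)\varphi \leq f$ at that point. The following lemma is a version of the localization argument in \cite{Chen}.

\begin{lemma}
\label{local}
Let $(M,g(t))$, $t \in (-\infty,T)$, be a complete Ricci flow. Given $p \in M$, $t_1 < T$, and $\eta > 0$, there is a compact set $Z \subset M \times (-\infty,t_1]$ with the following property. If $c > 0$, and $F$ is a continuous function on $M \times (-\infty,t_1]$ satisfying $(\partial_t - \Delta)F \leq -cF^2$ at every point of $Z$ where $F > 0$, then $F(p,t_1) \leq \eta/c$.
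\end{lemma}

\textbf{Proof.}
Put $t_0 = t_1 - 2/\eta$. Choose $r > 0$ such that $\Ric \leq (n-1)\,r^{-2}$ on $B_t(p,r)$ for all $t \in [t_0,t_1]$, and let
\[D(x,t) = d_t(p,x) + 2n\,r^{-1}\,(t-t_0).\]
By Lemma 8.3(a) in \cite{Perelman}, at each point with $d_t(p,x) > r$ the function $D$ has a smooth upper barrier $\tilde D$ with $|\nabla \tilde D| = 1$ and $(\partial_t - \Delta)\tilde D \geq 0$ at that point.

Fix a smooth nonincreasing function $\phi: \mathbb{R} \to [0,1]$ such that $\phi = 1$ on $(-\infty,1]$, $\phi = 0$ on $[2,\infty)$, and $\phi'^2 \leq C\phi$. For $\ell > r + 2n\,r^{-1}(t_1-t_0)$, we put $\psi = \phi(D/\ell)$ and
\[Z = \{(x,t): t_0 \leq t \leq t_1, \; d_t(p,x) \leq 2\ell\}.\]
The set $Z$ is compact, since the metrics are complete.

Suppose that $(t-t_0)\,\psi F$ has a positive maximum on $Z$. If the maximum point satisfies $d_t(p,x) \leq r$, then $\psi = 1$ nearby. Otherwise, we replace $D$ by $\tilde D$. In both cases we replace $F$ by its lower barrier. At the maximum point, we have $\psi\,\nabla F = -F\,\nabla\psi$, hence
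\[0 \leq \psi F - c\,(t-t_0)\,\psi F^2 + C\,\ell^{-2}\,(t-t_0)\,F,\]
where $C$ depends only on $\phi$. Thus $c\,(t-t_0)\,\psi F \leq 1 + C\,\ell^{-2}\,(t_1-t_0)$ on $Z$. It follows that $c\,F(p,t_1) \leq \eta/2 + C\,\ell^{-2}$, and it remains to choose $\ell$ large. \\

Let $S' \subset S$ be closed $G$-invariant complex cones in $\fg$. A \textit{weight} for $(S,S')$ is a continuous $K$-invariant function $W: S \to [0,\infty)$ with zero set $S'$, such that $W(\lambda v) = |\lambda|^2\,W(v)$ for $\lambda \in \C$. Given constants $c,\kappa \geq 0$, we say that a curvature operator $R$ has \textit{property $P(c,\kappa)$} if the following holds: whenever $\delta > 0$, $\rho + \delta W \geq 0$ on $S$, and equality holds at some $v \in S \setminus S'$, we have
\[(Q(R)v,\bar v) \geq (c\,\delta^2 - \kappa\,s\,\delta)\,W(v).\]

\begin{proposition}
\label{criterion}
Let $(M,g(t))$, $t \in (-\infty,T)$, be a complete Ricci flow or K\"ahler--Ricci flow such that $\rho \geq 0$ on $S'$ at all points in space-time. Assume that $R + \varepsilon I$ has property $P(c,\kappa)$ at all points in space-time and for all $\varepsilon > 0$. Finally, assume one of the following:
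\begin{itemize}
\item[(a)] $\kappa = 0$ and $c > 0$.
\item[(b)] $\kappa = \frac{1}{4}$, $c > 0$, $n \leq 7$, and $s \geq 0$.
\item[(c)] $\kappa = \frac{1}{4}$, $n \leq 7$, $s \geq 0$, and there is a constant $b > 0$ such that $\rho + b\,s\,W \geq 0$ on $S$ at all points in space-time.
\end{itemize}
Then $\rho \geq 0$ on $S$ at all points in space-time.
\end{proposition}

\textbf{Proof.}
Fix $p$, $t_1$, and $\eta$, and let $Z$ be the set given by Lemma \ref{local}. For $\varepsilon \in (0,1)$, we put
\[R_\varepsilon = R + \varepsilon\,e^{A(t-t_1)}\,I,\]
and denote by $\rho_\varepsilon$ and $s_\varepsilon$ the Hermitian form and the scalar curvature of $R_\varepsilon$. If $A$ is large, depending only on $n$ and $\sup_Z |R|$, then $(D_t - \Delta)R_\varepsilon \geq Q(R_\varepsilon)$ on $Z$. Taking the trace gives
\begin{equation}
\label{scal}
(\partial_t - \Delta)\,s_\varepsilon \geq \frac{2}{n}\,s_\varepsilon^2 \quad \text{on $Z$.}
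\end{equation}

Let $\delta_\varepsilon(x,t)$ be the smallest number $\delta \geq 0$ such that $\rho_\varepsilon + \delta W \geq 0$ on $S$ at $(x,t)$. Since $\rho_\varepsilon$ is strictly positive on the unit vectors in $S'$, the function $\delta_\varepsilon$ is finite and continuous. Moreover, wherever $\delta_\varepsilon > 0$, equality holds for some $v \in S \setminus S'$. We extend $v$ by parallel transport, first in time and then along radial geodesics. Then $W(v)$ is constant, and $-\rho_\varepsilon(v)/W(v)$ is a smooth lower barrier for $\delta_\varepsilon$. Property $P(c,\kappa)$ now gives
\begin{equation}
\label{delta}
(\partial_t - \Delta)\,\delta_\varepsilon \leq \kappa\,s_\varepsilon\,\delta_\varepsilon - c\,\delta_\varepsilon^2
\end{equation}
at each point of $Z$ where $\delta_\varepsilon > 0$.

We will apply Lemma \ref{local} to functions of the form $F = \delta_\varepsilon - \beta\,s_\varepsilon$, where $\beta \geq 0$ is a constant. Suppose that $(\partial_t - \Delta)F \leq -c'F^2$ at each point of $Z$ where $F > 0$, with $c' > 0$ independent of $\varepsilon$ and $Z$. Then $\rho_\varepsilon + (\beta s_\varepsilon + \eta/c')\,W \geq 0$ on $S$ at $(p,t_1)$. Letting first $\varepsilon \to 0$ and then $\eta \to 0$, we conclude that $\rho + \beta\,s\,W \geq 0$ on $S$ at all points in space-time.

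In case (a), we take $\beta = 0$, and the assertion follows from (\ref{delta}).

In case (b), we take $\beta = 1/(2c)$. Where $F > 0$, we have $s_\varepsilon \leq 2c\,\delta_\varepsilon$ and $F \leq \delta_\varepsilon$. Hence (\ref{scal}) and (\ref{delta}) imply $(\partial_t - \Delta)F \leq -\frac{c}{2}\,F^2$. This reduces case (b) to case (c).

In case (c), we have $\delta_\varepsilon \leq b\,s_\varepsilon$. We take $\beta = \frac{15}{16}\,b$, so that $F \leq \frac{1}{16}\,b\,s_\varepsilon$. Where $F > 0$, we obtain
\[(\partial_t - \Delta)F \leq \Big( \frac{1}{4} - \frac{15}{16} \cdot \frac{2}{7} \Big)\,b\,s_\varepsilon^2 = -\frac{b}{56}\,s_\varepsilon^2 \leq -\frac{4}{b}\,F^2.\]
Therefore, the hypothesis in (c) remains true with $b$ replaced by $\frac{15}{16}\,b$. Iterating this step proves the assertion. \\

\section{Application to adjoint orbits}

Fix $v \in \fg$, and let $T_v = [\fg,v]$ be the tangent space to its orbit. For Hermitian forms $\chi_1,\chi_2$ on $\fg$, we define
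\[q(\chi_1,\chi_2) = \sum_{\alpha,\beta} \chi_1(b_\alpha,b_\beta)\,\chi_2([b_\alpha,v],[b_\beta,v]).\]
Thus, the last term in (\ref{Q}) is $q(\rho,\rho)$. Part (ii) of the next lemma is the observation underlying \cite{Wilking}.

\begin{lemma}
\label{pairing}
\leavevmode
\begin{itemize}
\item[(i)] The pairing $q$ is symmetric, and depends only on the restrictions of $\chi_1$ and $\chi_2$ to $T_v$.
\item[(ii)] If $\chi \geq 0$ on $T_v$, then $q(\chi,\chi) \geq 0$.
\item[(iii)] If $y \in \fg$ and $\tau = |(\cdot,y)|^2$, then $q(\tau,\chi) = \chi([y,v])$. In particular, $q(\tau,\tau) = 0$.
\item[(iv)] Suppose that $v$ lies in the nilradical $\fn$ of a parabolic subalgebra of $\fg$, and that $\fn$ is contained in the kernel of $\chi$. Then $q(\chi,\chi) = 0$.
\end{itemize}
\end{lemma}

\textbf{Proof.}
Let $\Pi = \sum_\alpha b_\alpha \otimes [b_\alpha,v]$, so that $q(\chi_1,\chi_2) = (\chi_1 \otimes \chi_2)(\Pi,\Pi)$. For $\xi,\xi' \in \fg$, we have
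\[(\Pi,\xi \otimes \xi') = ([\xi,v],\xi') = (v,[\xi',\xi]).\]
Hence $\Pi$ is antisymmetric. Since $\Pi \in \fg \otimes T_v$, it follows that $\Pi \in T_v \otimes T_v$. This proves (i) and (ii).

Statement (iii) follows from $\sum_\alpha (b_\alpha,y)\,b_\alpha = y$ and $([y,v],y) = 0$.

In (iv), the parabolic subalgebra is $\fn^\perp$. For $\xi,\xi' \in \fn^\perp$, we have $[\xi',\xi] \in \fn^\perp$, so $(\Pi,\xi \otimes \xi') = 0$. This means that $\Pi \in \fn \otimes \fg + \fg \otimes \fn$, and (iv) follows. \\

We first deal with the elements that are not nilpotent. Here an invariant weight is available. For elements of rank two, the following argument is essentially contained in \cite{BCRW}.

\begin{proposition}
\label{invariant.weight}
Let $S \subset \fg$ be a closed $G$-invariant complex cone, and let $S'$ be the set of nilpotent elements of $S$. Define $W(v) = \frac{1}{2} \sum_i |\lambda_i(v)|^2$, where the $\lambda_i(v)$ are the eigenvalues of $v$ on $\C^n$. Then every curvature operator has property $P(2,0)$.
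\end{proposition}

\textbf{Proof.}
Suppose that $\rho + \delta W \geq 0$ on $S$, with equality at $v \in S \setminus S'$. Put $y = R\bar v$. Since $W$ is constant on the orbit of $v$, the holomorphic map $\xi \mapsto \Ad_{\exp \xi} v$ pulls back $\rho$ to a function with a minimum at $\xi = 0$. The complex Hessian of this function is $\rho([\xi,v])$. Hence $\rho \geq 0$ on $T_v$, and $q(\rho,\rho) \geq 0$ by Lemma \ref{pairing}.

The vanishing of the first derivative gives $([\xi,v],y) = 0$ for all $\xi \in \fg$. Thus $v$ and $y$ commute, and can be simultaneously triangularized. Using Schur's inequality $\sum_i |\lambda_i(y)|^2 \leq 2\,|y|^2$, we obtain
\[\delta\,W(v) = |(v,y)| = \tfrac{1}{2}\,|\tr(vy)| \leq W(v)^{1/2}\,|y|.\]
Therefore, (\ref{Q}) implies $(Q(R)v,\bar v) \geq 2\,|y|^2 \geq 2\,\delta^2\,W(v)$. \\

We now turn to the nilpotent elements. Let $\mathcal{D}$ be the cone of decomposable bivectors in $\fg$, and let $N_0$ be the set of nilpotent elements of $\mathcal{D}$. In the Riemannian case, the inequality $\rho \geq 0$ on $N_0$ is the weak PIC1 condition, and on $\mathcal{D}$ it is the weak PIC2 condition. In the K\"ahler case, $\mathcal{D}$ consists of the matrices of rank at most one in $\mathfrak{gl}(m,\C)$. The two conditions then mean that the orthogonal bisectional curvature and the bisectional curvature, respectively, are nonnegative.

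Consider first the Riemannian case with $n \leq 7$. The nilpotent $O(n,\C)$-orbits are classified by their Jordan types, which are the partitions of $n$ in which each even part has even multiplicity (see \cite{Collingwood-McGovern}, Section 5.1). Omitting parts equal to $1$, the only types that can occur outside $N_0$ are
\[(3,2,2), \quad (3,3), \quad (5), \quad (7).\]
Adding these to $N_0$ one after the other, we obtain the closed cones
\begin{align*}
N_1 &= \{v^3 = 0, \; \operatorname{rank} v^2 \leq 1\}, & N_2 &= \{v^3 = 0\}, \\
N_3 &= \{v^5 = 0\}, & N_4 &= \{v^7 = 0\}.
\end{align*}
The last one contains all nilpotent elements. Some of the inclusions $N_{j-1} \subset N_j$ are equalities if $n < 7$. We define
\begin{align*}
W_1(v) &= |v \wedge v|, & W_2(v) &= \|\Lambda^2(v^2)\|^{1/2}, \\
W_3(v) &= \|v^4\|^{1/2}, & W_4(v) &= \|v^6\|^{1/3}.
\end{align*}
Here $v \wedge v \in \Lambda^4 \C^n$, $\Lambda^2(v^2)$ is the endomorphism of $\Lambda^2 \C^n$ induced by $v^2$, and $\|\cdot\|$ is the Hilbert--Schmidt norm. The list of Jordan types shows that $W_j$ is a weight for $(N_j,N_{j-1})$.

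In the K\"ahler case with $m = 3$, let $N$ be the cone of all nilpotent elements of $\mathfrak{gl}(3,\C)$. We will see that $W_2$ is a weight for $(N,N_0)$.

In each of these five cases, we denote the pair of cones by $(S,S')$ and the weight by $W$. Note that $W = |P|^{2/d}$ for a $G$-equivariant polynomial map $P$ of degree $d$ defined on $\fg$. In particular, $W$ is smooth on a neighborhood of $S \setminus S'$ in $\fg$. We denote by $\partial W$ the complex linear part of its differential.

\begin{lemma}
\label{normal.form}
Let $v \in S \setminus S'$. There exist the nilradical $\fn$ of a parabolic subalgebra of $\fg$, an isotropic subspace $L \subset \C^n$ with orthonormal basis $z_1,\hdots,z_k$, and a number $\gamma \in (0,\frac{1}{2}]$ with the following properties:
\begin{itemize}
\item[(i)] $v \in \fn \subset S$, and $P(\fn)$ is contained in a line.
\item[(ii)] $W(\Ad_g v) = W(v)\,|g\zeta|^{2\gamma}$ for all $g \in G$, where $\zeta = z_1 \wedge \hdots \wedge z_k$.
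\item[(iii)] Unless $W = W_1$, there are orthonormal vectors $\omega_\nu \in \fn$, orthogonal to $\Lambda^2 L$, such that $\sum_\nu |\partial W(\omega_\nu)|^2 \geq \frac{1}{3}\,W$ at $v$.
\end{itemize}
\end{lemma}

\textbf{Proof.}
Let $e_1,\hdots,e_n$ be an orthonormal basis of $\mathbb{R}^n$. We put $z_j = (e_{2j-1} + i\,e_{2j})/\sqrt{2}$ and $L_j = \operatorname{span}\{z_1,\hdots,z_j\}$. In each of the four Riemannian cases, $\fn$ will be the nilradical of the stabilizer of an isotropic flag. We will see that $\fn \subset S$, and that $W$ does not vanish identically on $\fn$. Since $S \setminus S'$ is a single $O(n,\C)$-orbit, $v$ then lies in the nilradical attached to some isotropic flag of the same type. As $O(n)$ acts transitively on such flags, we can choose the basis so that $v \in \fn$. In each case, (ii) follows from the formula for $P$ on $\fn$ and the equivariance of $P$.

\textit{Case 1:} $W = W_1$ and $n = 7$. We use the flag $L_3$. The elements of $\fn$ have the form $x = a \wedge e_7 + x'$ with $a \in L_3$ and $x' \in \Lambda^2 L_3$. We have $x^2 = -a \otimes a$ and $x^3 = 0$. Moreover, $x \wedge x = 2\,a \wedge e_7 \wedge x'$ is a multiple of $z_1 \wedge z_2 \wedge z_3 \wedge e_7$. The Hodge dual of this four-vector is a multiple of $z_1 \wedge z_2 \wedge z_3$. Hence (i) and (ii) hold with $L = L_3$ and $\gamma = \frac{1}{2}$.

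\textit{Case 2:} $W = W_2$ and $n \geq 6$. We use the flag $L_2$. The elements of $\fn$ have the form
\[x = z_1 \wedge a_1 + z_2 \wedge a_2 + c_0\,z_1 \wedge z_2, \qquad a_1,a_2 \in \operatorname{span}_\C \{e_5,\hdots,e_n\}.\]
Let $\Gamma_{ij} = a_i \cdot a_j$. Then $x^2 = -\sum_{i,j} \Gamma_{ij}\,z_i \otimes z_j$ and $x^3 = 0$, and
\[\Lambda^2(x^2) = \det \Gamma \; (z_1 \wedge z_2) \otimes (z_1 \wedge z_2).\]
We take $L = L_2$ and $\gamma = \frac{1}{2}$.

On $\fn$, we have $W = |\det \Gamma|^{1/2}$. Where $W > 0$, this gives $\partial W = \frac{1}{2}\,W \sum_i a_i^* \cdot da_i$ with $a_i^* = \sum_j (\Gamma^{-1})_{ij}\,a_j$. Since $a_i^* \cdot a_j^* = (\Gamma^{-1})_{ij}$, we have $W^{-2} = |\det \Gamma^{-1}| \leq |a_1^*|^2\,|a_2^*|^2$. Taking for $\omega_\nu$ the bivectors $z_i \wedge e_l$ with $i \leq 2$ and $l \geq 5$, we obtain
\[\sum_\nu |\partial W(\omega_\nu)|^2 = \tfrac{1}{4}\,W^2\,(|a_1^*|^2 + |a_2^*|^2) \geq \tfrac{1}{2}\,W.\]

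\textit{Case 3:} $W = W_3$ and $n \geq 5$. We use the flag $L_1 \subset L_2$. The elements of $\fn$ have the form
\[x = c_1\,z_1 \wedge \bar z_2 + z_1 \wedge a_1 + z_2 \wedge a_2 + c_0\,z_1 \wedge z_2,\]
with $a_1,a_2$ as in Case 2. We have $x^4 = c_1^2\,(a_2 \cdot a_2)\,z_1 \otimes z_1$ and $x^5 = 0$. We take $L = L_1$ and $\gamma = \frac{1}{2}$. On $\fn$, we have $W = |c_1|\,|a_2 \cdot a_2|^{1/2}$. Taking for $\omega_\nu$ the bivectors $z_1 \wedge \bar z_2$ and $z_2 \wedge e_l$ with $l \geq 5$, we obtain
\[\sum_\nu |\partial W(\omega_\nu)|^2 = \frac{W^2}{4}\,\Big( \frac{1}{|c_1|^2} + \frac{|a_2|^2}{|a_2 \cdot a_2|^2} \Big) \geq \tfrac{1}{2}\,W.\]

\textit{Case 4:} $W = W_4$ and $n = 7$. We use the flag $L_1 \subset L_2 \subset L_3$. The elements of $\fn$ satisfy
\[x \equiv c_1\,z_1 \wedge \bar z_2 + c_2\,z_2 \wedge \bar z_3 + c_3\,z_3 \wedge e_7 \mod [\fn,\fn],\]
and $x^6 = -(c_1c_2c_3)^2\,z_1 \otimes z_1$. We take $L = L_1$ and $\gamma = \frac{1}{3}$. On $\fn$, we have $W = |c_1c_2c_3|^{2/3}$. Taking for $\omega_\nu$ the three bivectors displayed above, we obtain
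\[\sum_\nu |\partial W(\omega_\nu)|^2 = \tfrac{1}{9}\,W^2 \sum_i |c_i|^{-2} \geq \tfrac{1}{3}\,W.\]

\textit{Case 5:} The K\"ahler case with $m = 3$. Choose a unitary basis $w_1,w_2,w_3$ of the space of $(1,0)$-vectors in which $v$ is strictly upper triangular. Let $\fn$ consist of the elements
\[x = c_1\,w_1 \wedge \bar w_2 + c_2\,w_2 \wedge \bar w_3 + c_0\,w_1 \wedge \bar w_3.\]
These have the form considered in Case 2, with $z_1 = w_1$, $z_2 = \bar w_3$, $a_1 = c_1 \bar w_2$, and $a_2 = -c_2 w_2$. Hence $W = |c_1c_2|$, which vanishes exactly if the matrix $x$ has rank at most one. Statements (i) and (ii) hold with $L = \operatorname{span}\{w_1,\bar w_3\}$ and $\gamma = \frac{1}{2}$. Taking for $\omega_\nu$ the bivectors $w_1 \wedge \bar w_2$ and $w_2 \wedge \bar w_3$, we obtain
\[\sum_\nu |\partial W(\omega_\nu)|^2 = \tfrac{1}{4}\,(|c_1|^2 + |c_2|^2) \geq \tfrac{1}{2}\,W.\]
This completes the proof. \\

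From now on, $e_{2k+1},\hdots,e_n$ denotes a real orthonormal basis of the orthogonal complement of $L \oplus \bar L$. The indices $i,j$ run from $1$ to $k$, and the index $l$ runs from $2k+1$ to $n$. We put $\mu = \sum_i \bar z_i \wedge z_i$. The next lemma controls the linear error term.

\begin{lemma}
\label{linear.term}
In the situation of Lemma \ref{normal.form}, let $R$ be a curvature operator with $\rho \geq 0$ on $\mathcal{D}$. Then
\[\gamma \sum_{i,l} \rho(z_i \wedge e_l) + 2\gamma \sum_{i<j} \rho(z_i \wedge z_j) + \gamma^2\,\rho(\mu) \leq \frac{s}{8}.\]
\end{lemma}

\textbf{Proof.}
Define
\begin{align*}
X_1 &= \sum_i \rho(z_i \wedge \bar z_i), & X_2 &= \sum_{i<j} \rho(z_i \wedge z_j), & X_3 &= \sum_{i<j} \rho(z_i \wedge \bar z_j), \\
X_4 &= \sum_{i,l} \rho(z_i \wedge e_l), & X_5 &= \sum_{l<l'} \rho(e_l \wedge e_{l'}).
\end{align*}
All these numbers are nonnegative. In the Riemannian case, this is clear. In Case 5, the form $\rho$ depends only on the orthogonal projection of its argument to $\fg$, and each of the bivectors above projects to a matrix of rank at most one. Computing the trace of $R$ gives
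\[\frac{s}{8} = \tfrac{1}{4}\,X_1 + \tfrac{1}{2}\,(X_2 + X_3 + X_4) + \tfrac{1}{4}\,X_5.\]

By the first Bianchi identity, we have
\[\rho(z_i \wedge \bar z_i,z_j \wedge \bar z_j) = \rho(z_i \wedge \bar z_j) - \rho(z_i \wedge z_j)\]
for $i \neq j$. Hence $\rho(\mu) = X_1 + 2X_3 - 2X_2$. The expression to be estimated is therefore equal to
\[\gamma^2\,X_1 + 2\gamma(1-\gamma)\,X_2 + 2\gamma^2\,X_3 + \gamma\,X_4.\]
Since $0 < \gamma \leq \frac{1}{2}$, the assertion follows by comparing coefficients. \\

\begin{proposition}
\label{nilpotent.weight}
Let $(S,S')$ and $W$ be as in one of the five cases above, and let $R$ be a curvature operator with $\rho \geq 0$ on $\mathcal{D}$. Then $R$ has property $P(0,\frac{1}{4})$ in Case 1, and property $P(\frac{1}{3},\frac{1}{4})$ in the other cases.
\end{proposition}

\textbf{Proof.}
Suppose that $\rho + \delta W \geq 0$ on $S$, with equality at $v \in S \setminus S'$. Let $\fn$, $L$, and $\gamma$ be given by Lemma \ref{normal.form}, and put $y = R\bar v$. In what follows, $W$ and its derivatives are evaluated at $v$. Let $\sigma$ and $\sigma_0$ denote the complex Hessian of $W$ and $W$ times the complex Hessian of $\log W$, respectively. These are Hermitian forms on $\fg$, and
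\[\sigma = \sigma_0 + W^{-1}\,|\partial W|^2.\]

The holomorphic map $(\xi,x) \mapsto \Ad_{\exp \xi}(v+x)$ sends $\fg \times \fn$ to $S$, and the image of its differential at the origin is $T_v + \fn$. The first and second derivative tests for $\rho + \delta W$ give
\begin{equation}
\label{variation}
(\cdot,y) = -\delta\,\partial W \quad \text{and} \quad \rho + \delta\sigma \geq 0 \qquad \text{on $T_v + \fn$.}
\end{equation}
By Lemma \ref{pairing}, we have $q(\rho+\delta\sigma,\rho+\delta\sigma) \geq 0$. Hence (\ref{Q}) implies
\begin{equation}
\label{two.errors}
(Q(R)v,\bar v) \geq 2\,|y|^2 - 2\delta\,q(\rho,\sigma) - \delta^2\,q(\sigma,\sigma).
\end{equation}

We next compute $\sigma$ on $T_v$. Differentiating the identity in Lemma \ref{normal.form}(ii) along $g = \exp(\lambda\xi)$, $\lambda \in \C$, we find
\[\partial W([\xi,v]) = \gamma\,W\,\langle \xi\zeta,\zeta \rangle = \gamma\,W\,(\xi,\mu), \qquad \sigma_0([\xi,v]) = W\,H(\xi),\]
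where $\langle \cdot,\cdot \rangle$ is the Hermitian inner product and
\begin{align*}
H(\xi) &= \gamma\,\big( |\xi\zeta|^2 - |\langle \xi\zeta,\zeta \rangle|^2 \big) \\
&= \gamma \sum_{i,l} |(\xi,z_i \wedge e_l)|^2 + 2\gamma \sum_{i<j} |(\xi,z_i \wedge z_j)|^2.
\end{align*}
For any bivector $\omega$, we have $\sum_{\alpha,\beta} \rho(b_\alpha,b_\beta)\,(b_\alpha,\omega)\,\overline{(b_\beta,\omega)} = \rho(\omega)$. Consequently, $q(\rho,\sigma)$ is $W$ times the expression in Lemma \ref{linear.term}. This gives
\begin{equation}
\label{first.error}
q(\rho,\sigma) \leq \frac{s}{8}\,W.
\end{equation}

It remains to estimate $q(\sigma,\sigma)$. The function $\log W = \frac{1}{d} \log |P|^2$ is plurisubharmonic, so $\sigma_0 \geq 0$. Since $P(\fn)$ lies in a line, $\log W$ is pluriharmonic on $\fn$ near $v$. Hence $\fn$ is contained in the kernel of $\sigma_0$, and $q(\sigma_0,\sigma_0) = 0$ by Lemma \ref{pairing}(iv). Let $\tau = |(\cdot,y)|^2$. By (\ref{variation}), we have $\delta\sigma = \delta\sigma_0 + (\delta W)^{-1}\,\tau$ on $T_v$. Using Lemma \ref{pairing}(iii), we obtain
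\begin{equation}
\label{second.error}
\delta^2\,q(\sigma,\sigma) = 2\,W^{-1}\,q(\tau,\sigma_0) = 2\,W^{-1}\,\sigma_0([y,v]) = 2\,H(y).
\end{equation}

Write $|y|^2 = Y_1 + Y_2$, where $Y_2 = \sum_{i<j} |(y,z_i \wedge z_j)|^2$. Since $\gamma \leq \frac{1}{2}$, Bessel's inequality implies $H(y) \leq \frac{1}{2}\,Y_1 + Y_2$. Substituting (\ref{first.error}) and (\ref{second.error}) into (\ref{two.errors}), we conclude that
\[(Q(R)v,\bar v) \geq Y_1 - \frac{s}{4}\,\delta\,W.\]
As $Y_1 \geq 0$, this proves the assertion in Case 1. In the other cases, Bessel's inequality, (\ref{variation}), and Lemma \ref{normal.form}(iii) give
\[Y_1 \geq \sum_\nu |(\omega_\nu,y)|^2 = \delta^2 \sum_\nu |\partial W(\omega_\nu)|^2 \geq \tfrac{1}{3}\,\delta^2\,W.\]
This completes the proof. \\

In Case 1, the missing quadratic term is replaced by the following a priori bound.

\begin{lemma}
\label{initial.bound}
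There is a constant $b > 0$ such that every curvature operator in dimension $7$ with $\rho \geq 0$ on $\mathcal{D}$ satisfies $\rho(v) + b\,s\,|v \wedge v| \geq 0$ for all $v \in \Lambda^2 \C^7$.
\end{lemma}

\textbf{Proof.}
The sectional curvatures are nonnegative, so $|R| \leq C\,s$. By the normal form for complex skew-symmetric matrices under unitary congruence, we can write $v = \sum_{i=1}^3 \lambda_i\,u_{2i-1} \wedge u_{2i}$, where $u_1,\hdots,u_6$ are orthonormal and $\lambda_1 \geq \lambda_2 \geq \lambda_3 \geq 0$. Then $|v \wedge v| \geq 2\lambda_1\lambda_2$. The bivector $v_0 = \lambda_1\,u_1 \wedge u_2$ is decomposable, and $|v - v_0| \leq \sqrt{2}\,\lambda_2$. Hence
\[\rho(v) \geq \rho(v_0) - C\,|R|\,\lambda_1\lambda_2 \geq -C\,s\,|v \wedge v|,\]
as claimed. \\

\section{Proof of the main theorems}

\textbf{Proof of Theorem \ref{main.theorem}.}
By assumption, $\rho \geq 0$ on $N_0$. Propositions \ref{invariant.weight} and \ref{criterion}(a), applied with $S = \mathcal{D}$, show that $\rho \geq 0$ on $\mathcal{D}$. In particular, $s \geq 0$, and Proposition \ref{nilpotent.weight} applies to $R + \varepsilon I$ for every $\varepsilon > 0$.

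We claim that $\rho \geq 0$ on $N_j$ for $j = 1,\hdots,4$. Suppose that this is known for $N_{j-1}$, and that $N_j \neq N_{j-1}$. If $j = 1$, the claim follows from Proposition \ref{nilpotent.weight}, Lemma \ref{initial.bound}, and Proposition \ref{criterion}(c). If $j \geq 2$, it follows from Proposition \ref{nilpotent.weight} and Proposition \ref{criterion}(b).

Thus $\rho \geq 0$ on all nilpotent elements. We now apply Propositions \ref{invariant.weight} and \ref{criterion}(a) with $S = \fg$. It follows that $\rho \geq 0$ on $\fg$, which means that the curvature operator is nonnegative. \\

\textbf{Proof of Theorem \ref{kahler}.}
As above, the hypothesis $\rho \geq 0$ on $N_0$ implies $\rho \geq 0$ on $\mathcal{D}$, and hence $s \geq 0$. If $m \leq 2$, every nilpotent element of $\fg$ lies in $N_0$. If $m = 3$, Case 5 of Proposition \ref{nilpotent.weight} and Proposition \ref{criterion}(b) show that $\rho \geq 0$ on all nilpotent elements. Propositions \ref{invariant.weight} and \ref{criterion}(a) then give $\rho \geq 0$ on $\fg$. Since $R$ vanishes on the orthogonal complement of $\fg$, the curvature operator is nonnegative. \\

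\textbf{Proof of Theorem \ref{isotropic}.}
We may assume that $M$ is simply connected. We use three known facts.

First, for $n \geq 5$, nonnegative isotropic curvature implies $|R| \leq C(n)\,s$ (see \cite{Brendle-Naff}, Remark 2.2).

Second, for a Ricci flow with nonnegative isotropic curvature, the set of orthonormal four-frames with zero isotropic curvature is invariant under parallel transport in each interior time slice. This is Proposition 8 in \cite{Brendle-Schoen}. It is stated there for compact manifolds, but the proof applies Bony's maximum principle \cite{Bony} in a neighborhood of a given path, and does not use compactness.

Third, along a complete Ricci flow with bounded curvature on compact time intervals, the restricted holonomy group does not change. In particular, a K\"ahler structure or a product decomposition at one time persists for all times (B.~Kotschwar \cite{Kotschwar}).

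Suppose that (i) fails, so that some four-frame has zero isotropic curvature at a time $t_0$. If the holonomy group of $g(t_0)$ were $SO(n)$, it would act transitively on four-frames, and all isotropic curvatures of $g(t_0)$ would vanish. The scalar curvature is a multiple of their average, so $g(t_0)$ would be flat, a contradiction. This leaves three cases.

\textit{Case 1:} The flow splits as a nontrivial product $M_1 \times M_2$. Let $z,w$ be complex vectors tangent to $M_1$ with $z \cdot z = z \cdot w = 0$. Choose a unit vector $e$ tangent to $M_2$, and a number $\lambda \in \C$ with $\lambda^2 = -w \cdot w$. Then $z$ and $w + \lambda e$ span an isotropic subspace, and $\rho(z \wedge w) = \rho(z \wedge (w + \lambda e)) \geq 0$. Thus $M_1$ is weakly PIC1, and so is $M_2$. By Theorem \ref{main.theorem}, both factors have nonnegative curvature operator.

\textit{Case 2:} $n = 6$ and the flow is K\"ahler. Since the elements of $N_0 \subset \mathfrak{gl}(3,\C)$ represent isotropic planes, the orthogonal bisectional curvature is nonnegative. Hence Theorem \ref{kahler} applies.

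\textit{Case 3:} The holonomy group is irreducible, different from $SO(n)$, and not contained in $U(3)$. By Berger's holonomy theorem (see \cite{Besse}, Chapter 10), each $g(t)$ is either symmetric or has holonomy $G_2$. Since $g(t)$ is not flat, its scalar curvature is positive somewhere. This rules out $G_2$, as well as symmetric spaces of noncompact type. Therefore, $g(t)$ is a symmetric space of compact type, and has nonnegative curvature operator.

In each case, (ii) holds. This completes the proof.

\begin{thebibliography}{99}

\bibitem{BCRW}
R.~Bamler, E.~Cabezas-Rivas, and B.~Wilking, \textit{The Ricci flow under almost non-negative curvature conditions,} Invent. Math. 217, 95--126 (2019)

\bibitem{Besse}
A.~Besse, \textit{Einstein manifolds,} Springer-Verlag, 1987

\bibitem{Bony}
J.M.~Bony, \textit{Principe du maximum, in\'egalit\'e de Harnack et unicit\'e du probl\`eme de Cauchy pour les op\'erateurs elliptiques d\'eg\'en\'er\'es,} Ann. Inst. Fourier 19, 277--304 (1969)

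\bibitem{Brendle}
S.~Brendle, \textit{Ricci flow with surgery on manifolds with positive isotropic curvature,} Ann. of Math. 190, 465--559 (2019)

\bibitem{Brendle-Naff}
S.~Brendle and K.~Naff, \textit{Rotational symmetry of ancient solutions to the Ricci flow in higher dimensions,} Geom. Topol. 27, 153--226 (2023)

\bibitem{Brendle-Schoen}
S.~Brendle and R.~Schoen, \textit{Classification of manifolds with weakly $1/4$-pinched curvatures,} Acta Math. 200, 1--13 (2008)

\bibitem{Brendle-Tsiamis}
S.~Brendle and R.~Tsiamis, \textit{Ricci flow on manifolds with positive isotropic curvature in all dimensions,} arXiv:2610.02325

\bibitem{Cao-Xie}
H.-D.~Cao and J.~Xie, \textit{Four-dimensional ancient solutions to the Ricci flow with nonnegative isotropic curvature,} arXiv:2612.39757

\bibitem{Chen}
B.-L.~Chen, \textit{Strong uniqueness of the Ricci flow,} J. Diff. Geom. 82, 363--382 (2009)

\bibitem{Cho-Li}
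J.H.~Cho and Y.~Li, \textit{Ancient solutions to the Ricci flow with isotropic curvature conditions,} Math. Ann. 387, 1009--1041 (2023)

\bibitem{Collingwood-McGovern}
D.~Collingwood and W.~McGovern, \textit{Nilpotent orbits in semisimple Lie algebras,} Van Nostrand Reinhold, 1993

\bibitem{Hamilton}
R.~Hamilton, \textit{Four-manifolds with positive curvature operator,} J. Diff. Geom. 24, 153--179 (1986)

\bibitem{Kotschwar}
B.~Kotschwar, \textit{Ricci flow and the holonomy group,} J. Reine Angew. Math. 690, 133--161 (2014)

\bibitem{Li-Ni}
X.~Li and L.~Ni, \textit{K\"ahler-Ricci shrinkers and ancient solutions with nonnegative orthogonal bisectional curvature,} J. Math. Pures Appl. 138, 28--45 (2020)

\bibitem{Perelman}
G.~Perelman, \textit{The entropy formula for the Ricci flow and its geometric applications,} arXiv:math/0211159

\bibitem{Wilking}
B.~Wilking, \textit{A Lie algebraic approach to Ricci flow invariant curvature conditions and Harnack inequalities,} J. Reine Angew. Math. 679, 223--247 (2013)

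\end{thebibliography}

\end{document}
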